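\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\hh}{{\widehat h}}

\begin{document}
\title[An open image theorem away from $2$]{An Open Image Theorem Away From $2$ for the Iterated Preimages of a Polynomial}
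\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be a polynomial of degree $d\ge 3$ over a number field, whose reduction at some prime not dividing $d-1$ has degree $d-1$. Almost every polynomial in $\ZZ[z]$ is of this kind. We prove, unconditionally, that at every base point which is neither periodic nor postcritical, the Galois group of the tree of preimages has Hausdorff dimension $1$, and the odd part of its index is finite.
\end{abstract}

\maketitle

Let $K$ be a number field, let $\varphi(z)=a_dz^d+\cdots+a_0\in K[z]$ have degree $d\ge3$, and let $\hh$ be its canonical height. Given $\alpha\in K$, put
\[
K_n\ =\ K(\varphi^{-n}(\alpha))\ ,\qquad G_n\ =\ \Gal(K_n/K)\ .
\]
The points of $\varphi^{-n}(\alpha)$ have height $\hh(\alpha)/d^n$, and they are the basic examples of dynamical small points. Favre and Rivera-Letelier \cite{FRL} estimated how evenly the conjugates of a small point spread over the Berkovich line. Rumely and Winburn \cite{RW} made that estimate explicit by bounding the Lipschitz constant which appears in it. Equidistribution is one way of saying that Galois orbits are large, and the question behind it is how large the Galois groups themselves are.

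Call $\alpha$ \emph{admissible} if it is not periodic and is not of the form $\varphi^j(c)$ with $\varphi'(c)=0$ and $j\ge1$. The iterated preimages of an admissible point are distinct, and they form a rooted $d$-ary tree $T$. Thus $G_n$ lies in the automorphism group $W_n$ of the first $n$ levels of $T$. This is the $n$-fold wreath product of $S_d$, of order $(d!)^{(d^n-1)/(d-1)}$. By analogy with Serre's open image theorem, one expects $[W_n:G_n]$ to be bounded unless $\varphi$ has some special structure; see \cite{JSurvey}.

The purpose of this paper is to prove this expectation up to a small power of $2$, for almost every $\varphi$ and for every $\alpha$. We say that $\varphi$ has \emph{simple degeneration} at a finite place $v$ if
\begin{equation}\label{Hyp}
|a_i|_v\le1\ \text{ for all $i$}\ ,\qquad |a_d|_v<1\ ,\qquad |(d-1)\,a_{d-1}|_v=1\ .
\end{equation}
For $\varphi\in\ZZ[z]$, such a place exists when some prime divides $a_d$ but not $(d-1)a_{d-1}$. This holds on a set of density $1$ (see \S\ref{ExSec}).

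\begin{theorem}\label{DimThm}
Let $K$ be a number field, and let $\varphi\in K[z]$ have degree $d\ge3$ and simple degeneration at some place. Let $\alpha\in K$. Then
\[
\lim_{n\to\infty}\frac{\log\,[K_n:K]}{\log|W_n|}\ =\ 1
\]
if and only if $\alpha$ is admissible.
\end{theorem}

\noindent The limit is the Hausdorff dimension of $G=\varprojlim G_n$ in $\Aut(T)$.

\smallskip
We obtain Theorem \ref{DimThm} from a description of the groups themselves. Write $W_k'$ for the commutator subgroup of $W_k$. It has index $2^k$, and consists of the elements which are even on each of the $k$ levels. Our main result is

\begin{theorem}\label{MainThm}
Let $K$ and $\varphi$ be as in Theorem $\ref{DimThm}$, and let $\alpha\in K$ be admissible. Then for each $k\ge1$ and all sufficiently large $n$,
\[
(W_k')^{d^n}\ \subseteq\ \Gal(K_{n+k}/K_n)\ \subseteq\ (W_k)^{d^n}\ .
\]
In particular, for large $n$ the group $\Gal(K_{n+1}/K_n)$ contains $(A_d)^{d^n}$, and
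$[W_n:G_n]=M\cdot2^{o(d^n)}$ with an odd integer $M$ independent of $n$.
\end{theorem}

This is enough for the application which led Odoni to these groups.

\begin{corollary}\label{PrimeCor}
Under the hypotheses of Theorem $\ref{MainThm}$, for every $a\in K$ the primes of $K$ dividing some nonzero term of the sequence $\varphi^n(a)-\alpha$ have density zero.
\end{corollary}

Odoni \cite{Od} showed that $G_n=W_n$ when $\varphi$ has generic coefficients. Over number fields, surjectivity has been proved for specially chosen pairs $(\varphi,\alpha)$ (\cite{St}, \cite{Lo1}, \cite{BJ}, \cite{Sp}), and there are finite index theorems for unicritical polynomials at preperiodic base points (\cite{JDens}, \cite{HT}). Hilbert irreducibility controls any fixed number of levels for most $\varphi$, which gives small rather than zero density in Corollary \ref{PrimeCor} (\cite{Ju}). The work closest to ours is that of Bridy and Tucker \cite{BT}, who prove finite index for cubic polynomials at arbitrary base points. Over number fields they assume the $abc$ conjecture, a case of Vojta's conjecture, and eventual stability. The last of these asks that $\varphi^n(z)-\alpha$ have a bounded number of irreducible factors. It was conjectured for all non-periodic $\alpha$ by Jones and Levy \cite{JL}, and Tucker and Zhu \cite{TZ} have shown that it can fail. Theorem \ref{MainThm} needs none of the three assumptions, and it holds in every degree $d\ge3$.

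We do not prove that the power of $2$ in the index is bounded, and we do not estimate how large $n$ must be.

\smallskip
The conditional proofs look for a new ramified prime at each level. We use the single place $v$ instead. An orbit which lingers for $k$ steps near the Gauss point has ramification index about $(d-1)^k$. Quantitative equidistribution shows that a typical conjugate of a distant preimage is only mildly ramified, but that some conjugates linger for much longer than the typical time. The excess ramification at those conjugates supplies the Galois elements we need.

Several ingredients come from elsewhere. Equidistribution is played against local Galois theory in \cite{Lo2} and \cite{FP}, and the Kummer description of preimages near a totally ramified point appears in \cite{In}. The determinants in \S\ref{PrelimSec} follow Baker \cite{Ba}. The uses of Siegel's theorem and of martingales follow Jones \cite{JDens}. The genus argument in \S\ref{IsoSec} is in the spirit of Pakovich \cite{Pa}, and Lemma \ref{DoubleComm} is standard in the theory of branch groups \cite{Gr}.

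\smallskip
The plan is as follows. Section \ref{BerkSec} describes the dynamics at $v$, and \S\ref{PrelimSec} gives two equidistribution estimates. In \S\ref{LocalSec} we find the Galois group of a fixed number of levels over a distant preimage. In \S\ref{IsoSec} we show that different backward orbits generate different towers of fields. Section \ref{GroupSec} contains the group theory, \S\ref{ProofSec} the proofs of the results above, and \S\ref{ExSec} some examples.

\section{The Berkovich Projective Line at $v$}\label{BerkSec}

From now on $\varphi$ satisfies (\ref{Hyp}). Fix an embedding $\Kbar\subset\CC_v$, write $|\cdot|=|\cdot|_v$, and put
\[
m=d-1\ge2\ ,\qquad \theta=m/d\ ,\qquad R=1/|a_d|>1\ .
\]
When we replace $K$ by a finite extension, we replace $v$ by the place which the embedding induces. This preserves (\ref{Hyp}).

As in \cite{RW}, $D(a,r)$ and $D(a,r)^-$ are the closed and open discs in $\CC_v$. The disc $D(a,r)$ determines a point $\zeta_{a,r}$ and a closed disc $\cD(a,r)$ of the Berkovich line. The logarithmic path distance is $\rho$, so $d\rho=dr/r$. For background, see \cite{BR}.

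\begin{lemma}\label{Geometry}
The polynomial $\varphi$ has a zero $b$ with $|b|=R$, and the following hold.

$(1)$ $\varphi$ maps $D(0,1)$ into itself, and $|\varphi(z)|=|z-b|\,|z|^m/R$ for $|z|>1$. The preimage of $D(0,R^m)^-$ consists of $D(0,R)^-$, where $\varphi$ has degree $m$, and $D(b,R)^-$, where it has degree $1$.

$(2)$ Let $1<|y|<R^m$ and $u^m=y/a_{d-1}$. The preimages of $y$ in $D(0,R)^-$ are $u\epsilon_1,\dots,u\epsilon_m$, where the $\epsilon_i$ are units with distinct residues. If $y$ is algebraic over $K_v$, the $\epsilon_i$ are unramified over $K_v(u)$.

$(3)$ There is a critical point in $D(0,1)$, and there is exactly one finite critical point $c$ outside it. The point $c$ is simple, and $R<|\varphi(c)|<|\varphi^2(c)|<\cdots\to\infty$.

$(4)$ For each $y\in\CC_v$ and $n\ge1$, the polynomial $\varphi^n(z)-y$ has at least $d^{n-1}$ simple roots.
\end{lemma}

\begin{proof}
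The Newton polygon gives $m$ zeros in $D(0,1)$ and one of absolute value $R$, and (1) follows. In (2), the polynomial $\varphi(uZ)/y-1$ has integral coefficients and reduces to $Z^m-1$. This is separable, so Hensel's lemma applies.

The reduction of $\varphi'$ has degree $d-2\ge1$. Hence $\varphi'$ has $d-2$ zeros in $D(0,1)$ and one zero $c$ with $|c|=R/|d|\ge R$. Since $c\notin D(b,R)^-$, we have $|\varphi(c)|\ge R^m>R$. Also $|\varphi(z)|=|z|^d/R$ when $|z|>R$. This proves (3).

For (4), first suppose $|y|\le1$. The preimage of $y$ in $D(b,R)^-$ is not critical, and by (3) it is not in the forward orbit of a critical point. Its preimages under $\varphi^{n-1}$ are $d^{n-1}$ simple roots. If $|y|>1$, the orbit of a multiple root passes through $c$, and $\varphi^j(c)=y$ for at most one $j\ge1$. So the multiple roots have total multiplicity at most $2d^{n-1}$.
\end{proof}

Put $E=D(0,R)$. Then $\varphi^{-1}(E)$ is the disjoint union of
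\[
E_0=D(0,R^{1/m})\quad\text{and}\quad E_1=D(b,R^{2-m})\ ,
\]
which lie in $E$ and map onto it with degrees $m$ and $1$. For a word $\omega=\omega_0\cdots\omega_{\ell-1}$ in the letters $0,1$, let $[\omega]$ be the set of $z$ with $\varphi^j(z)\in E_{\omega_j}$ for all $j<\ell$. Thus $[0^k]=D(0,R^{1/m^k})$, and every $z\in[0^k1]$ has $|z|=R^{1/m^k}$.

For $z$ algebraic over $K_v$, let $e(z)$ be the ramification index of $K_v(z)/K_v$. Let $e_k$ be the order of $R^{1/m^k}$ modulo $|K_v^\times|$, so that $e_k=m^k/\gcd(m^k,\ord_v(a_d))$. There is a $k_*$ such that $e_{k+1}=me_k$ for all $k\ge k_*$.

\begin{lemma}\label{RamLemma}
If $k\ge0$ and $z\in[0^k1]$ is algebraic over $K_v$, then $e(z)=\lcm\big(e(\varphi(z)),e_k\big)$.
\end{lemma}

\begin{proof}
Put $y=\varphi(z)$. If $k=0$, then $z$ is the only preimage of $y$ of absolute value $R$, so $K_v(z)=K_v(y)$. Let $k\ge1$. The value group of $K_v(z)$ contains $|K_v(y)^\times|$ and $|z|$. By Lemma \ref{Geometry}(2) it is contained in the value group of $K_v(u)$. Since $m$ is a unit, the latter is generated by $|K_v(y)^\times|$ and $|u|=|z|$.
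\end{proof}

A \emph{piece of level $\ell$} is a maximal disc $B$ in $\varphi^{-\ell}(E)$. Write $r(B)$ for its radius and $\deg B$ for the degree of $\varphi^\ell:B\to E$. The degrees of the pieces of level $\ell$ add up to $d^\ell$.

\begin{lemma}\label{PieceLemma}
Let $B$ be a piece of level $\ell\ge1$. Then $r(B)\ge R^{1-(m-1)\ell}$. Any disc containing $B$, of radius less than $r(B)R^{1/\deg B}$, lies in $E$ and meets no other piece of level $\ell$.
\end{lemma}

\begin{proof}
The first assertion holds because $\varphi$ has Lipschitz constant at most $R^{m-1}$ on $E$. (Compare the formula in \cite{RW} relating the Lipschitz constant to the Gauss pre-image radius.)

Let $R\le r<R^m$. By Lemma \ref{Geometry}(1),(2) and induction, each maximal disc of $\varphi^{-\ell}(D(0,r))$ is of one of two kinds. A disc $D(0,r')$ with $1<r'<R^m$ pulls back to one disc of each kind. A disc inside the annulus $1<|z|<R^m$ pulls back to $d$ discs of its own kind. The number of maximal discs is therefore independent of $r$, and each contains exactly one piece. The one containing $B$ has radius $r(B)(r/R)^{1/\deg B}$, and it lies in $E$. Now let $r\to R^m$.
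\end{proof}

For each place $w$ of $K$, put $\lambda_w(z)=\lim d^{-n}\log^+|\varphi^n(z)|_w$. Write $\lambda=\lambda_v$ and $\lambda_0=(1-\frac1m)\log R$. For $|z|>R$ one has $\lambda(z)=\log|z|-\frac1m\log R$, and it follows that
\begin{equation}\label{Sublevel}
\varphi^{-\ell}(E)\ =\ \{z:\lambda(z)\le\lambda_0d^{-\ell}\}\ .
\end{equation}
Let $\mu$ be the canonical measure of $\varphi$ on the Berkovich line over $\CC_v$. By (\cite{BR}, Chapter 10) it satisfies $\varphi^*\mu=d\mu$, the function $\lambda$ vanishes on its support, and
\begin{equation}\label{Potential}
\lambda(\zeta)\ =\ \int\log\diam_\infty(\zeta\vee_\infty\xi)\,d\mu(\xi)-\tfrac1m\log R\ .
\end{equation}
Here $\diam_\infty(\zeta\vee_\infty\xi)$ is the radius of the smallest disc containing $\zeta$ and $\xi$. The Berkovich disc attached to a piece $B$ of level $\ell$ has mass $\mu(B)=d^{-\ell}\deg B$.

A \emph{set of level $\ell$} is a Boolean combination $Y\subset\CC_v$ of the sets $\varphi^{-j}(E_0)$ and $\varphi^{-j}(E_1)$ with $0\le j<\ell$. We write $\mu(Y)$ for the total mass of the pieces of level $\ell$ in $Y$. Under $\mu$ the letters $\omega_j$ are independent, and each is $0$ with probability $\theta$. For instance
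\[
Y_k\ :=\ \CC_v\setminus\bigcup_{s<k}[0^s1]
\]
is a set of level $k$, with $\mu(Y_k)=\theta^k$.

\section{Preliminary Lemmas on Equidistribution}\label{PrelimSec}

We write $\Pr$ and $\EE$ for probability and expectation as $\sigma$ runs over $\Gal(\Kbar/K)$ with its Haar measure. Extend each $|\cdot|_w$ to $\Kbar$. With the usual weights $n_w$, for $x\in\Kbar^\times$ we have
\[
\sum_wn_w\,\EE\log|\sigma x|_w=0\ ,\qquad \sum_wn_w\,\EE\,\lambda_w(\sigma x)=\hh(x)\ .
\]
In this section $C$ and $C_w$ denote constants depending only on $K$, $\varphi$ and $v$, with $C_w=0$ for all but finitely many $w$. Put
\[
g_w(z,z')\ =\ \lambda_w(z)+\lambda_w(z')-\log|z-z'|_w-\tfrac1m\log|a_d|_w\ .
\]

\begin{lemma}[cf.\ \cite{Ba}]\label{BakerLemma}
There are polynomials $P_i\in K[z]$ of degree $i$ such that, for $N\ge2$ and $0\le i<N$,
\begin{equation}\label{BasisBound}
\log|P_i(z)|_w\ \le\ i\lambda_w(z)+C_w\log N\ .
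\end{equation}
For any set $S$ of $N$ points, $\sum_{z\ne z'\in S}g_w(z,z')\ge-C_wN\log N$.
\end{lemma}

\begin{proof}
Write $i=\sum i_rd^r$ in base $d$, with digit sum $s(i)=O(\log N)$, and put $P_i(z)=\prod_r\varphi^r(z)^{i_r}$. Since $\log^+|z|_w\le\lambda_w(z)+C_w$, we get (\ref{BasisBound}). The leading coefficient of $P_i$ is $a_d^{(i-s(i))/m}$. Hence $\Delta=\det(P_i(z))_{i<N,\,z\in S}$ satisfies
\[
2\log|\Delta|_w\ \ge\ \sum_{z\ne z'}\big(\log|z-z'|_w+\tfrac1m\log|a_d|_w\big)-C_wN\log N\ .
\]
On the other hand, (\ref{BasisBound}) gives $\log|\Delta|_w\le(N-1)\sum_{z\in S}\lambda_w(z)+C_wN\log N$.
\end{proof}

The next result is a variant of the theorem of Favre and Rivera-Letelier \cite{FRL}. We need it with a constant independent of the field $F$.

\begin{proposition}\label{OneDim}
Let $F/K$ be finite, let $x\in\Kbar$, and put $N=[F(x):F]$. If $\cA$ is an event depending only on $\sigma|_F$, and $Y$ is a set of level $\ell\ge1$, then
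\[
\big|\Pr(\cA\text{ and }\sigma x\in Y)-\Pr(\cA)\mu(Y)\big|\ \le\ C\,d^{\ell/2}\Big(\hh(x)+\frac{\log 2N}N\Big)^{1/2}\ .
\]
\end{proposition}

\begin{proof}
We may assume $d^\ell\le N$. Put $L=\lceil\log_dN\rceil\ge\ell$. Consider a set $S\subset\CC_v$ of $N$ points, with uniform probability measure $\nu$. For $\xi=\zeta_{a,r}$, put $\mu_\xi=\mu(\cD(a,r))$ and $k_\xi=\#(S\cap D(a,r))$, and let $1_\xi$ be the indicator function of $\cD(a,r)$. We use the formula for the energy as an integral over the tree (\cite{FRL}):
\[
g_v(z,z')\ =\ \int\big(1_\xi(z)-\mu_\xi\big)\big(1_\xi(z')-\mu_\xi\big)\,d\rho(\xi)\ .
\]
To check it, restrict to discs inside a large disc $D(0,r_0)$. The integral of $1_\xi(\zeta)1_\xi(\zeta')$ is then $\log r_0-\log\diam_\infty(\zeta\vee_\infty\zeta')$, and (\ref{Potential}) evaluates the other three terms. Summing over pairs gives $\sum_{z\ne z'}g_v(z,z')=\int Q\,d\rho$, where
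\begin{align*}
Q(\xi)&=k_\xi(k_\xi-1)-2(N-1)k_\xi\mu_\xi+N(N-1)\mu_\xi^2\\
&=\tfrac{N-1}N(k_\xi-N\mu_\xi)^2-k_\xi(1-k_\xi/N)\ .
\end{align*}

Let $\Sigma$ be the set of discs in $E$ which contain a piece of level $L$. On $\Sigma$ we have $Q\ge\frac12(k_\xi-N\mu_\xi)^2-k_\xi$, and $\int_\Sigma k_\xi\,d\rho\le CNL$ by Lemma \ref{PieceLemma}. For discs inside a piece $B$ of level $L$ we use $Q\ge-2Nk_\xi\mu_\xi$. By (\ref{Sublevel}) and (\ref{Potential}), each $z\in B$ satisfies
\[
\int_0^{r(B)}\mu(\cD(z,r))\,\frac{dr}r\ =\ \lambda(\zeta_{z,r(B)})-\lambda(z)\ \le\ \lambda_0d^{-L}\ ,
\]
so these discs contribute at least $-2\lambda_0N$ in total. For all other discs $\mu_\xi\in\{0,1\}$, and then $Q\ge0$. Therefore
\[
\cE(S):=\int_\Sigma\Big(\frac{k_\xi}N-\mu_\xi\Big)^2d\rho\ \le\ \frac2{N^2}\sum_{z\ne z'}g_v(z,z')+C\frac{\log N}N\ .
\]

By Lemma \ref{PieceLemma}, above each piece $B$ of level $\ell$ there is a segment of $\Sigma$ of length $(\log R)/\deg B$, on which $\mu_\xi=\mu(B)$ and $k_\xi/N\ge\nu(B)$. These segments are disjoint. The Cauchy--Schwarz inequality gives
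\[
\sum_B\max\big(0,\nu(B)-\mu(B)\big)\ \le\ C\big(d^\ell\cE(S)\big)^{1/2}\ .
\]
By (\ref{Sublevel}), the $\nu$-mass outside the pieces is at most $\min(1,Cd^\ell\int\lambda\,d\nu)$. Applying both bounds to $Y$ and to its complement, we get
\begin{equation}\label{Discrep}
|\nu(Y)-\mu(Y)|\ \le\ C\,d^{\ell/2}\Big(\cE(S)+\int\lambda\,d\nu\Big)^{1/2}\ .
\end{equation}

Now take $S=\sigma S_0$, where $S_0$ is the set of conjugates of $x$ over $F$. The product formula gives $\sum_wn_w\EE\sum_{z\ne z'}g_w(z,z')=2N(N-1)\hh(x)$. Using Lemma \ref{BakerLemma} at the places $w\ne v$, we obtain $\EE\,\cE(S)\le C(\hh(x)+(\log N)/N)$. Also $\EE\int\lambda\,d\nu\le C\hh(x)$. Given $\sigma|_F$, the point $\sigma x$ is uniformly distributed on $\sigma S_0$. The result follows on averaging (\ref{Discrep}).
\end{proof}

For pairs of points we need only an upper bound.

\begin{proposition}\label{TwoDim}
Let $x,y\in\Kbar$, and let $1\le l\le k$ and $\delta\ge\theta^{-k}$ be integers. Suppose no nonzero polynomial over $K$, of degree less than $\delta$ in each variable, vanishes at $(x,y)$. Then
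\[
\Pr\big(\sigma x\in[0^k],\ \sigma y\in[0^l]\big)\ \le\ 9d^2\theta^{k+l}+C\,d^k\Big(\hh(x)+\hh(y)+\frac{\log\delta}\delta\Big)\ .
\]
\end{proposition}

\begin{proof}
The numbers $P_i(x)P_j(y)$ with $0\le i,j<\delta$ are linearly independent over $K$. So there are conjugates $(x_r,y_r)$ of $(x,y)$, for $1\le r\le\delta^2$, with $\Delta=\det\big(P_i(x_r)P_j(y_r)\big)\ne0$. By (\ref{BasisBound}),
\begin{equation}\label{DetBound}
\log|\sigma\Delta|_w\ \le\ \delta\sum_r\big(\lambda_w(\sigma x_r)+\lambda_w(\sigma y_r)\big)+C_w\delta^2\log\delta\ .
\end{equation}

We improve this at $v$. The $\cO_v$-module spanned by $P_0,\dots,P_{\delta-1}$ has a basis $Q_0,\dots,Q_{\delta-1}$ with $z^i\mid Q_i$. Using the $Q_i$ in place of the $P_i$ does not change $|\sigma\Delta|$, and we still have $\log|Q_i|\le\delta\lambda+C\log\delta$. On $D(0,R^{1/m^{k-1}})$ we have $\lambda\le d^{1-k}\log R$. Hence on $[0^k]$ the Schwarz lemma gives
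\[
\log|Q_i|\ \le\ C\log\delta+(\delta d^{1-k}-im^{-k})\log R\ .
\]
If $i\ge2d\theta^k\delta$, the right side is at most $C\log\delta-\delta d^{-k}\log R$. The same bound holds for $Q_j$ on $[0^l]$ if $j\ge2d\theta^l\delta$.

Thus in a row with $(\sigma x_r,\sigma y_r)\in[0^k]\times[0^l]$, every entry gains a factor $R^{-\delta d^{-k}}$, except in a fixed set of at most $9d^2\theta^{k+l}\delta^2$ columns. If there are $J(\sigma)$ such rows, we may subtract
\[
\big(J(\sigma)-9d^2\theta^{k+l}\delta^2\big)\,\delta d^{-k}\log R
\]
from the right side of (\ref{DetBound}) for $w=v$. The expectation of $J(\sigma)/\delta^2$ is the probability to be bounded. The product formula for $\Delta$ now gives the result.
\end{proof}

\section{Galois Groups over a Distant Preimage}\label{LocalSec}

Let $\alpha\in K$ be admissible. Constants may now also depend on $\alpha$. We identify the vertices of $T$ with the iterated preimages of $\alpha$, all of which are admissible. For a vertex $x$, put $x_j=\varphi^j(x)$ and $\deg x=[K(x):K]$. We call $j$ a \emph{drop} for $x$ if $K(x_j)\ne K(x_{j+1})$.

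A vertex of level $n$ has degree at most $d^n$, so $\hh(x)\le\hh(\alpha)/\deg x$. By Northcott's theorem only finitely many vertices have bounded degree. Moreover, when $x$ is a vertex the error in Proposition \ref{OneDim} is at most
\begin{equation}\label{Err}
C\,d^\ell N^{-1/3}\ .
\end{equation}

\begin{lemma}\label{Typical}
There is a constant $A$ such that, for all large $t$, every vertex $y$ with $\deg y\le2^t$ satisfies $\Pr\big(e(\sigma y)\le t^A\big)\ge3/4$.
\end{lemma}

\begin{proof}
Let $l$ be least with $\theta^l\le t^{-2}$, and put $N_1=(t^2d^l)^3$. Let $J$ be least with $\deg y_J<N_1$. For $j<J$, Proposition \ref{OneDim} with $F=K$ gives $\Pr(\sigma y_j\in Y_l)\le Ct^{-2}$. There are at most $t$ drops. So with probability at least $3/4$ we have $\sigma y_j\notin Y_l$ at every drop $j<J$. In that case Lemma \ref{RamLemma} shows that $e(\sigma y)$ divides $\lcm(e(\sigma y_J),e_l)$. This is at most $N_1m^l$, which is bounded by a power of $t$.
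\end{proof}

\begin{proposition}\label{TwoTrans}
For all but finitely many vertices $\gamma$, the Galois group of $\varphi(z)-\gamma$ over $K(\gamma)$ is doubly transitive.
\end{proposition}

\begin{proof}
Let $x$ be a child of $\gamma$, so $x_1=\gamma$, and suppose $t=\log_2\deg x$ is large. Put
\[
k=k_*+1+\lfloor A\log_2t\rfloor\ ,\qquad N_0=d^{9k}\ ,\qquad I=\lfloor\sqrt t\rfloor\ .
\]
Enlarging $A$, we may assume $\theta^k\le t^{-2}$. If $e\le t^A$ is a positive integer, then $\ord_p(e)<k-k_*\le\ord_p(e_k)$ for each prime $p\mid m$. Hence
\begin{equation}\label{LcmFacts}
e_k\nmid\lcm(e,e_{k-1})\ ,\qquad\lcm(e,e_{k+1})=m\cdot\lcm(e,e_k)\ .
\end{equation}
We use (\ref{Err}) in two ranges. If $\ell\le k+2$ and $N\ge N_0$, it is $o(\theta^k)$. If $\ell\le2I$ and $N\ge2^{t/2}$, it is smaller than any fixed power of $1/t$, and so is $o(\theta^{2k})$.

\smallskip
\emph{Step 1: $[K(x):K(x_I)]\ge N_0$.} Suppose not. Then $\deg x_I>2^t/N_0>N_0$, so there is a least $J>I$ with $[K(x_I):K(x_J)]\ge N_0$. Since $[K(x):K(x_J)]<dN_0^2$, there are only $O(\log t)$ drops $j<J$, and $\deg x_J\ge2^{t/2}$.

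Let $\cA$ be the event $e(\sigma x_J)\le t^A$. For each multiple $i$ of $k+1$ in $[0,I]$, let $\cB_i$ be the event $\sigma x_i\in[0^k1]$. Let $q$ be the number of these $i$, and put $\eta=\mu([0^k1])=\theta^k/d$. Lemma \ref{Typical} and Proposition \ref{OneDim}, applied to $x_i$ over $F=K(x_J)$, give $\Pr(\cA\cap\cB_i)\ge\eta/2$. Proposition \ref{OneDim}, applied to $x$ over $K$, gives $\Pr(\cB_i\cap\cB_{i'})\le2\eta^2$ for $i\ne i'$. Thus
\[
\Pr\Big(\cA\cap\bigcup_i\cB_i\Big)\ \ge\ \frac{q\eta}2-q^2\eta^2\ \ge\ \frac{q\eta}4\ .
\]
On this event $e_k$ divides $e(\sigma x)$. So $\sigma x_j\in Y_k$ for some drop $j<J$; otherwise $e(\sigma x)$ would divide $\lcm(e(\sigma x_J),e_{k-1})$, contrary to (\ref{LcmFacts}). For each $j<J$ we have $\Pr(\sigma x_j\in Y_k)\le2\theta^k$. It follows that $q=O(\log t)$. This is impossible for large $t$, since $q\ge I/(k+1)$.

\smallskip
\emph{Step 2.} Now let $\cA$ be the event $e(\sigma x_I)\le t^A$. Take $\epsilon\in\{0,1\}$, and let $\omega$ be the word $\epsilon0^k1$. By Step 1, Lemma \ref{Typical} and Proposition \ref{OneDim} over $F=K(x_I)$,
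\[
\Pr(\cA\text{ and }\sigma x\in[\omega])\ \ge\ \mu([\omega])/2\ .
\]
Let $Y$ be the set of $z\in[\omega]$ with $\varphi^j(z)\in Y_k$ for some $k+2\le j<I$. It has level $I+k$, and $\mu(Y)\le I\theta^k\mu([\omega])$. Proposition \ref{OneDim} over $K$ gives $\Pr(\sigma x\in Y)=o(\mu([\omega]))$. So there is a $\sigma\in\cA$ with $\sigma x\in[\omega]\setminus Y$.

For this $\sigma$, Lemma \ref{RamLemma} gives $e(\sigma\gamma)=\lcm(e(\sigma x_I),e_k)$. The $m$ preimages of $\sigma\gamma$ in $E_0$ lie in $[0^{k+1}1]$. By Lemma \ref{RamLemma} and (\ref{LcmFacts}), each has ramification index $m$ over $K_v(\sigma\gamma)$. They are therefore conjugate over that field, while the preimage in $E_1$ is rational over it.

Consequently the Galois group of $\varphi(z)-\gamma$ over $K(\gamma)$ has a subgroup which fixes one root and is transitive on the others. Taking $\epsilon=1$, we see that the stabilizer of $x$ is transitive on the other roots. Taking $\epsilon=0$, we see that $x$ is not fixed by the whole group.
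\end{proof}

In particular $(\varphi,\alpha)$ is eventually stable. This lets us compute norms, and so bring in the primes of good reduction.

\begin{proposition}\label{LocallyFull}
Let $k\ge1$. For all but finitely many vertices $\beta$, the Galois group of $\varphi^k(z)-\beta$ over $K(\beta)$ is $W_k$.
\end{proposition}

\begin{proof}
Enlarging $K$ can only shrink the group, so we may assume $c\in K$. We first show that the group contains a transposition, for all but finitely many $\beta$.

By Lemma \ref{Geometry}(3), $\varphi^k(z)-\varphi^k(c)=(z-c)^2h(z)$, where $h$ is separable and $h(c)\ne0$. Choose a finite set $S$ of places, outside which $\varphi$, $\alpha$ and $c$ are integral, and $2a_d$, $h(c)$ and $\disc(h)$ are units. Suppose that $\varphi^k(c)-\beta$ has odd order $s$ at a prime of $K(\beta)$ not above $S$. Then $s>0$. Over the completion, Hensel's lemma gives $\varphi^k-\beta=fh_1$, with $f$ monic, $f\equiv(z-c)^2$ and $h_1\equiv h$. We have $\ord f(c)=s$, and $(\varphi^k)'(c)=0$ gives $\ord f'(c)\ge s$. So $\disc(f)=f'(c)^2-4f(c)$ has odd order. The inertia group interchanges the roots of $f$ and fixes those of $h_1$.

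By Proposition \ref{TwoTrans} there is a level at which every vertex $\gamma$ has $\varphi^j(z)-\gamma$ irreducible over $K(\gamma)$ for all $j$. Fix such a $\gamma$, and let $\varphi^j(\beta)=\gamma$. The norm of $\varphi^k(c)-\beta$ from $K(\beta)$ to $K(\gamma)$ is an $S$-unit times $\varphi^{j+k}(c)-\gamma$. If there is no prime as above, this number has even order outside $S$, so it lies in one of finitely many square classes $uK(\gamma)^{\times2}$. Then $X=\varphi^{j+k-1}(c)$ is an $S$-integer for which $uZ^2=\varphi(X)-\gamma$ has a solution $Z\in K(\gamma)$. As $\varphi(X)-\gamma$ is separable of degree at least $3$, Siegel's theorem (\cite{HS}, Theorem D.8.3) allows only finitely many such $X$. The orbit of $c$ is infinite, so $j$ is bounded.

A doubly transitive group containing a transposition is symmetric, which settles $k=1$. For $k>1$, by induction the group maps onto $W_{k-1}$. The transposition must interchange two children of a single vertex $\beta'\in\varphi^{-(k-1)}(\beta)$. By the case $k=1$, the stabilizer of $\beta'$ induces $S_d$ on its children. The conjugates of the transposition therefore generate the kernel of $W_k\to W_{k-1}$.
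\end{proof}

\section{Backward Orbits Generating the Same Fields}\label{IsoSec}

A \emph{backward orbit} is a sequence $(\beta_n)_{n\ge0}$ in $\Kbar$ with $\varphi(\beta_{n+1})=\beta_n$. The following statement is what makes different parts of $T$ independent.

\begin{proposition}\label{Isogeny}
Let $(\beta_n)$ and $(\gamma_n)$ be backward orbits, with $\beta_0$ admissible. If $K(\beta_n)=K(\gamma_n)$ for all $n$, then $\beta_n=\gamma_n$ for all $n$.
\end{proposition}

\begin{proof}
It is enough to prove equality for infinitely many $n$. Discarding some initial terms and enlarging $K$, we may assume that $\beta_0,\gamma_0\in K\cap E$. By Proposition \ref{TwoTrans} we may also assume that $K(\beta_n)=K(\gamma_n)$ has degree $d^n$ over $K$ for all $n$. Let $n$ be large.

\smallskip
\emph{Step 1: a curve of small degree.} Let $l$ be least with $\theta^l\le n^{-2}$, and let $k$ be least with $e_k>d^{2l}$. Then $l<k=O(\log n)$. Let $\cB$ be the event $\sigma\beta_n\in[0^k1]$. Given the restriction of $\sigma$ to $K(\beta_{n-k-1})$, the point $\sigma\beta_n$ is uniform on a full fibre of $\varphi^{k+1}$ over a point of $E$. So $\cB$ is independent of that restriction, and $\Pr(\cB)=\theta^k/d$.

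On $\cB$ we have $e(\sigma\gamma_n)=e(\sigma\beta_n)>d^{2l}$. Hence $\sigma\gamma_j\in[0^l]$ for some $l<j\le n$; otherwise Lemma \ref{RamLemma} would give $e(\sigma\gamma_n)\le e(\sigma\gamma_l)\,m^l\le d^{2l}$. By independence, the indices $j\le n-k-1$ account for probability at most $n\theta^l\Pr(\cB)=o(\theta^k)$.

Put $\delta=d^{3k}$. If Proposition \ref{TwoDim} applied to $(\beta_n,\gamma_j)$ for every $n-k\le j\le n$, these indices would account for probability at most
\[
(k+1)\big(9d^2\theta^{k+l}+Cd^k(d^{k-n}+kd^{-3k})\big)\ =\ o(\theta^k)\ .
\]
This would contradict $\Pr(\cB)=\theta^k/d$. So for one of these $j$ there is a nonzero $F\in K[X,Y]$, of degree less than $\delta$ in each variable, with $F(\beta_n,\varphi^{n-j}(\gamma_n))=0$. It follows that $(\beta_n,\gamma_n)$ lies on a geometrically irreducible plane curve $\Gamma$ defined over a field $K'$, where
\[
\deg\Gamma\le n^A\ ,\qquad[K':K]\le n^A
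\]
for a constant $A$ independent of $n$.

\smallskip
\emph{Step 2: the images of $\Gamma$.} For $0\le i\le\sqrt n$, let $\Gamma_i$ be the image of $\Gamma$ under $(\varphi^i,\varphi^i)$. It has degree at most $d^in^A$. It contains $p_i=(\beta_{n-i},\gamma_{n-i})$, and each coordinate of $p_i$ has degree at least $d^{n-i}/n^A$ over $K'$. Hence both coordinates are nonconstant on $\Gamma_i$. Also $p_i$ has more conjugates than $\Gamma_i$ has singular points, so it is a smooth point.

Write $\cF_i=\Kbar(X_i,Y_i)\subset\cF_0$ for the function field of $\Gamma_i$, where $X_{i+1}=\varphi(X_i)$ and $Y_{i+1}=\varphi(Y_i)$. Put $u_i=[\cF_i:\Kbar(X_i)]$ and $r_i=[\cF_i:\cF_{i+1}]$. Then $u_{i+1}=u_id/r_i$.

Call $i$ \emph{full} if $[K'(\beta_{n-i}):K'(\beta_{n-i-1})]=d$. All but $O(\log n)$ indices are full. We claim that if $i$ is full, then $X_i$ has degree $d$ over $\cF_{i+1}$. Its minimal polynomial is defined over $K'(\Gamma_{i+1})$, because $\Gamma$ is geometrically irreducible. The coefficients are integral over $K'[X_{i+1}]$, so they are regular at the smooth point $p_{i+1}$. Specializing there gives a factor of $\varphi(z)-\beta_{n-i-1}$ over $K'(\beta_{n-i-1})$ of the same degree. This proves the claim, and the same argument applies to $Y_i$.

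So for full $i$, either $r_i=d$ or $u_{i+1}\le u_i/2$. For the other $i$ we have $u_{i+1}\le du_i$. Since $u_0\le n^A$ and $u_i\ge1$, all but $O(\log n)$ indices are full with $r_i=d$. Choose $t=\lfloor n^{1/3}\rfloor$ consecutive such indices $s,\dots,s+t-1$. Then $u_s=\cdots=u_{s+t}=:u$, and
\[
\cF_s=\cF_{s+t}(X_s)=\cF_{s+t}(Y_s)\ ,\qquad[\cF_s:\cF_{s+t}]=d^t\ .
\]

\smallskip
\emph{Step 3: one image is the diagonal.} Let $b_i$ be the total ramification of $X_i$ over finite values, on the smooth projective model of $\Gamma_i$. The genus of $\Gamma_i$ is at most that of $\Gamma$, so the Riemann--Hurwitz formula gives
\[
u-1\ \le\ b_i\ \le\ 2u+2n^{2A}\qquad(s\le i\le s+t)\ .
\]
The cover $X_s$ is the normalized pullback of the cover $X_{s+t}$ by $\varphi^t$. Its ramification over a point $z$ with $(\varphi^t)'(z)\ne0$ equals that of $X_{s+t}$ over $\varphi^t(z)$. By Lemma \ref{Geometry}(4), $b_s\ge d^{t-1}b_{s+t}\ge d^{t-1}(u-1)$. For large $n$ this forces $u=1$. In the same way $\cF_i=\Kbar(Y_i)$ for $s\le i\le s+t$.

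Thus $Y_i=M_i(X_i)$ for M\"obius transformations $M_i$ with $\varphi\circ M_i=M_{i+1}\circ\varphi$. For $i<s+t$ the map $M_i$ preserves the local degrees of $\varphi$. By Lemma \ref{Geometry}(3) it fixes $\infty$ and permutes the finite critical points, of which there are at least two. This leaves at most $d^2$ possibilities, so $M_i=M_{i+r}$ for some $i$ and some $r\ge1$.

The affine map $M_i$ then commutes with $\varphi^r$. It fixes $c$, the only finite critical point with unbounded $v$-adic orbit, and therefore also fixes $\varphi^r(c)\ne c$. So $M_i$ is the identity, and $\beta_{n-i}=\gamma_{n-i}$.
\end{proof}

\section{Some Auxiliary Group Theory}\label{GroupSec}

If a group $H$ acts faithfully on a set and $U$ is a subset, write $H[U]$ for the subgroup fixing every point outside $U$. For a vertex $\beta$ of a rooted $d$-ary tree, let $T_\beta$ be the subtree formed by $\beta$ and its descendants, and let $\partial T_\beta$ be its set of ends. We write $H[\beta]$ for the subgroup acting trivially off $T_\beta$, or off $\partial T_\beta$ when $H$ acts on ends.

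\begin{lemma}\label{DoubleComm}
Let $N$ be normal in $H$. If some $g\in N$ has $gU\cap U=\emptyset$, then $N$ contains the commutator subgroup of $H[U]$.
\end{lemma}

\begin{proof}
Let $a,b\in H[U]$. The element $ga^{-1}g^{-1}\in H[gU]$ commutes with $a$ and $b$. So $[a,b]=[aga^{-1}g^{-1},b]\in N$.
\end{proof}

\begin{lemma}\label{NormalLemma}
Let $N$ be a normal subgroup of $W_k$.

$(1)$ If $N$ moves a vertex of level less than $k$, it contains the subgroup $(A_d)^{d^{k-1}}$ of the kernel of $W_k\to W_{k-1}$.

$(2)$ If some $g\in N$ acts on the first level as a $3$-cycle, then $N\supseteq W_k'$.
\end{lemma}

\begin{proof}
Assertion (1) follows from Lemma \ref{DoubleComm} and conjugation. In (2), that lemma gives $N\supseteq(W_{k-1}')^d$. The quotient of $W_k$ by this subgroup is $V^d\rtimes S_d$, with $V=(\ZZ/2\ZZ)^{k-1}$. The commutators of $g$ with $V^d$, together with their conjugates, generate the vectors with sum zero. Modulo these vectors the group is $V\times S_d$, in which the conjugates of $g^2$ generate $A_d$. So $W_k/N$ is abelian.
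\end{proof}

Fix $k_0$ with $3^{k_0-1}\nmid d!$.

\begin{lemma}\label{Propagation}
Let $H$ be a closed group of automorphisms of the infinite $d$-ary tree. Suppose the stabilizer of every vertex $\beta$ induces $W_{k_0}$ on the first $k_0$ levels of $T_\beta$. Then for every $\beta$, the group $H[\beta]$ induces at least $A_d$ on the children of $\beta$.
\end{lemma}

\begin{proof}
Let $H_n$ be the image of $H$ in $W_n$. Let $P(n)$ be the assertion that the kernel of $H_n\to H_{n-1}$ contains $(A_d)^{d^{n-1}}$. It holds for $n\le k_0$.

Suppose $P(1),\dots,P(n)$ hold, and let $\beta$ have level $b<n$. We claim that $H_n[\beta]$ has an element acting as a $3$-cycle on the children of $\beta$. By $P(b+1)$ there is such an element in $H_{b+1}[\beta]$. Given one in $H_j[\beta]$ with $j<n$, lift it to $H_{j+1}$ and square it. The square permutes evenly the children of each vertex of level $j$ outside $T_\beta$. By $P(j+1)$ these permutations can be cancelled. This proves the claim.

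Now let $n\ge k_0$, and take any $\beta$ of level $n-k_0+1$. By hypothesis $H_n[\beta]$ is a normal subgroup of $W_{k_0-1}$. By the claim and Lemma \ref{NormalLemma}(2), it contains $W_{k_0-1}'$. So it contains an element of order $3^{k_0-1}$, for instance an adding machine on a ternary subtree. Lift this element to $g\in H_{n+1}$. Then $g^{d!}$ lies in $H_{n+1}[\beta]$ and moves a vertex of level $n$. As $H_{n+1}[\beta]$ is normal in $W_{k_0}$, Lemma \ref{NormalLemma}(1) gives $P(n+1)$.

So the claim holds for every $n$. By compactness, $H[\beta]$ contains an element acting as a $3$-cycle on the children of $\beta$. Its conjugates under the stabilizer of $\beta$ give $A_d$.
\end{proof}

We will also use the following theorem of Rubin (\cite{Ru}; see also \cite{BEM}). A faithful action of a group $H$ by homeomorphisms of $X$ is \emph{locally dense} if, for every open set $U$ and every $p\in U$, the closure of the $H[U]$-orbit of $p$ contains a neighbourhood of $p$.

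\begin{theorem}[Rubin]\label{Rubin}
If a group has faithful, locally dense actions on two locally compact Hausdorff spaces without isolated points, then there is an equivariant homeomorphism between them.
\end{theorem}

\section{Proofs of Theorems \ref{DimThm} and \ref{MainThm}, and Corollary \ref{PrimeCor}}\label{ProofSec}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $G\subseteq\Aut(T)$ be the image of $\Gal(\Kbar/K)$. By Proposition \ref{LocallyFull} there is an $n_0$ such that the stabilizer of every vertex of level at least $n_0$ induces $W_{k_0}$. Put $L=K_{n_0}$, and let $H\subseteq G$ be the image of $\Gal(\Kbar/L)$. We say that a property holds for \emph{deep} vertices if it holds for all but finitely many.

Proposition \ref{LocallyFull} also holds over $L$. So for each $k$, the stabilizer in $H$ of a deep vertex induces $W_k$. In particular $H$ has finitely many orbits $X_1,\dots,X_q$ on $\partial T$, and each is open and closed. Let $H_i$ be the profinite group which $H$ induces on $X_i$. Call $N\subseteq H_i$ \emph{rich} if, for deep $\beta$ with $\partial T_\beta\subseteq X_i$, the group $N[\beta]$ induces at least $A_d$ on the children of $\beta$.

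\smallskip
\emph{Step 1: every nontrivial normal subgroup of $H_i$ is rich.} The orbit $X_i$ lies in $\partial T_\gamma$ for some $\gamma$ of level $n_0$. Lemma \ref{Propagation} applies to the group $G^\gamma$ induced on $T_\gamma$ by the stabilizer of $\gamma$ in $G$. The image of $H$ is open in $G^\gamma$, so it contains $G^\gamma[\beta]$ for deep $\beta$. Hence $H_i$ itself is rich.

Let $N\ne1$ be normal in $H_i$. By Lemma \ref{DoubleComm} and transitivity, $N$ contains the commutator subgroup of $H_i[\beta']$ for every deep $\beta'$. Let $\beta$ be a child of $\beta'$. By Lemma \ref{NormalLemma}(2), $H_i[\beta']$ induces at least $W_2'$ on the first two levels of $T_{\beta'}$. So it contains an element $a$ which fixes $\beta$ and acts as $(12)$ on the children of $\beta$. Choose $b\in H_i[\beta]$ acting as $(123)$ on them. Then $[a,b]\in N[\beta]$ acts as a $3$-cycle, and its conjugates give $A_d$.

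\smallskip
\emph{Step 2.} For $j\ne i$, let $N_{ij}$ be the image in $H_i$ of the kernel of $H\to H_j$. We claim that $N_{ij}\ne1$. Suppose that $N_{ij}=1$. By Goursat's lemma $H_i\cong H_j/N_{ji}$. If $N_{ji}$ were nontrivial it would be rich, and then $H_j/N_{ji}$ would have an open pro-$2$ subgroup. But $H_i$ is rich, so it has no such subgroup. Hence $N_{ji}=1$, and one and the same quotient of $H$ acts faithfully on $X_i$ and on $X_j$.

By richness, $H_i[\beta]$ is transitive on $\partial T_\beta$ for deep $\beta$, and likewise for $H_j$. So both actions are locally dense. Theorem \ref{Rubin} gives an $H$-equivariant homeomorphism $\psi:X_i\to X_j$.

For deep $\beta$ with $\partial T_\beta\subseteq X_i$, the set $Z=\psi(\partial T_\beta)$ is a block of imprimitivity for $H_j$. Let $\gamma$ be the vertex of greatest level with $Z\subseteq\partial T_\gamma$. It is deep, by uniform continuity. The set $Z$ meets $\partial T_{\gamma'}$ for at least two children $\gamma'$ of $\gamma$. For each of these, $H_j[\gamma']$ fixes a point of $Z$ and so preserves $Z$. Hence $Z\supseteq\partial T_{\gamma'}$. Since the stabilizer of $\gamma$ is primitive on its children, $Z=\partial T_\gamma$. Write $\gamma=\psi(\beta)$.

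The same reasoning applies to $\psi^{-1}$. Both maps preserve inclusions, so $\psi$ takes the children of a deep vertex $\beta$ to children of $\psi(\beta)$. A backward orbit $(\beta_n)$ starting at a deep vertex thus gives a backward orbit $(\psi(\beta_n))$. Corresponding terms have the same stabilizer in $H$, so $L(\beta_n)=L(\psi(\beta_n))$. Proposition \ref{Isogeny} over $L$ gives $\beta_n=\psi(\beta_n)$. This contradicts $X_i\cap X_j=\emptyset$, and proves the claim.

\smallskip
\emph{Step 3.} Two rich subgroups of $H_i$ cannot commute, since one of them moves a deep vertex $\beta$ while the other has a nontrivial element supported in $\partial T_\beta$. By Steps 1 and 2, the iterated commutator of the groups $N_{ij}$, for $j\ne i$, is therefore a nontrivial normal subgroup of $H_i$. Hence it is rich. Its elements come from elements of $H$ acting trivially off $X_i$. (If $q=1$, use $H_1$ itself.)

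It follows that, for every deep vertex $\beta$, the group $G[\beta]$ induces at least $A_d$ on the children of $\beta$. Fix $k$. By Proposition \ref{LocallyFull} and Lemma \ref{NormalLemma}(2), for deep $\beta$ it induces at least $W_k'$ on the first $k$ levels of $T_\beta$. Taking the product over the vertices of level $n$, we get $(W_k')^{d^n}\subseteq\Gal(K_{n+k}/K_n)$ for large $n$.

The group $W_k'$ meets the kernel of $W_k\to W_{k-1}$ in a subgroup of index $2$. So for large $n$, the index of $\Gal(K_n/K_{n-1})$ in $(S_d)^{d^{n-1}}$ divides $2^{d^{n-k}}$. As $k$ is arbitrary, multiplying these indices gives $[W_n:G_n]=M\cdot2^{o(d^n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DimThm}]
If $\alpha$ is admissible, the limit is $1$ by Theorem \ref{MainThm}. In general $[K_n:K]\le(d!)^{N_n}$, where $N_n$ is the number of distinct points in $\bigcup_{j<n}\varphi^{-j}(\alpha)$. If $\alpha$ has period $r$, then $\varphi^{-j}(\alpha)\subseteq\varphi^{-j-r}(\alpha)$, so $N_n\le d^{n-1}+\cdots+d^{n-r}$. If $\alpha$ is a critical value of $\varphi^r$, then $\#\varphi^{-j}(\alpha)\le d^j(1-d^{-r})$ for $j\ge r$. In both cases the upper limit of the ratio is at most $1-d^{-r}$.
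\end{proof}

\begin{proof}[Proof of Corollary \ref{PrimeCor}]
Let $Z_n$ be the number of vertices of level $n$ fixed by a random element $g\in G$. Fix $n$. For all but finitely many of the primes in question, $\varphi^n(z)-\alpha$ has a root in the residue field. By Chebotarev's theorem their upper density is at most $\Pr(Z_n>0)$. We show that this tends to $0$.

Let $n$ be large, and condition on the image of $g$ in $G_{n-1}$. Its image in $G_n$ is uniform on a coset of $\Gal(K_n/K_{n-1})$. By Theorem \ref{MainThm} with $k=2$, this group contains $(A_d)^{d^{n-1}}$ and projects onto each factor $S_d$. Since $A_d$ is transitive, the conditional mean of $Z_n$ is $Z_{n-1}$. So $(Z_n)$ is eventually a nonnegative integer-valued martingale, and almost surely it is eventually constant.

Suppose $g$ fixes a vertex $\beta$ of level $n-1$. With conditional probability $1/2$ it permutes the children of $\beta$ evenly. In that case, multiplying by the copy of $A_d$ at $\beta$ produces at least two values of $Z_n$. So $Z_n\ne Z_{n-1}$ with conditional probability at least $1/d!$ whenever $Z_{n-1}>0$. The eventual value of $Z_n$ is therefore $0$ almost surely.
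\end{proof}

\section{Examples}\label{ExSec}

\noindent{\bf Example 1.} Fix $d\ge3$, and consider the polynomials $\varphi\in\ZZ[z]$ of degree $d$ with coefficients in $[-H,H]$. As $H\to\infty$, the proportion having simple degeneration at no prime $p$ with $d<p\le B$ tends to
\[
\prod_{d<p\le B}\Big(1-\frac{p-1}{p^2}\Big)\ .
\]
This product tends to $0$ as $B\to\infty$. So the theorems apply to a set of polynomials of density $1$. For each of them, they hold at every admissible base point in every number field.

\medskip
\noindent{\bf Example 2.} The polynomial $\varphi(z)=3z^3+z^2$ has simple degeneration at $3$. The critical point $0$ is fixed, and the orbit of the other critical point $-2/9$ contains no $3$-adic integer. Also $|\varphi(\alpha)|_\infty>|\alpha|_\infty$ for each nonzero integer $\alpha$. So every nonzero integer $\alpha$ is admissible, and
\[
[\QQ(\varphi^{-n}(\alpha)):\QQ]\ =\ 6^{(1+o(1))\,3^n/2}\ .
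\]

\medskip
\noindent{\bf Example 3.} One cannot allow the degree of the reduction to drop by two. For an odd prime $p$, let $\varphi(z)=pz^4+z^2$. Each polynomial $\varphi(z)-\beta$ is even, so its Galois group over $\QQ(\beta)$ has order at most $8$. The ratio in Theorem \ref{DimThm} is then at most $\log8/\log24$, for every $\alpha$.

\end{document}
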